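# Plücker coordinates for $p$-adic lattices, and two obstructions to deperfection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit projective embedding of the Witt vector affine Grassmannian. Its coordinates come from a single resultant and are sections of the determinant line bundle. This supplies the direct construction of sections left open by Bhatt and Scholze. We then disprove, for every $p$, Zhu's conjecture that the canonical finite type models of Witt vector Schubert varieties are Cohen–Macaulay. In our examples no equivariant model is Cohen–Macaulay. Finally, for $n\ge3$ we show that the affine Grassmannian of $SL_n$ has no structure of ind-finite type compatible with the action of the $p$-adic group.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p$, let $W=W(k)$, and let $n\ge2$. The letter $R$ denotes a perfect $k$-algebra, and $\mathbb A^d$ and $\mathbb P$ denote perfected affine and projective spaces. Every element of $W(R)[1/p]$ is uniquely of the form $\sum_j[x_j]p^j$. We call the $x_j$ its *digits*.

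Put $\Lambda=\Lambda_R=W(R)^n$. A *lattice* is a finitely generated projective submodule $L\subset\Lambda[1/p]$ with $L[1/p]=\Lambda[1/p]$. For $c\ge1$ define
$$\mathrm{Gr}(R)=\{L:\ \wedge^nL=W(R)\},\qquad X_c(R)=\{L\subset\Lambda:\ \wedge^nL=p^cW(R)\}.$$
The affine Grassmannian $\mathrm{Gr}$ of $SL_n$ is the union of the subfunctors $\mathrm{Gr}_m=\{L\subset p^{-m}\Lambda\}\cong X_{nm}$. For a partition $\lambda$ of $c$ with at most $n$ parts, the Schubert variety $X_{\le\lambda}\subset X_c$ is the closure of the $GL_n(W)$-orbit of $\operatorname{diag}(p^{\lambda_i})\Lambda$.

A *model* of a perfect scheme $X$ is a reduced $k$-scheme $X_0$ of finite type with perfection $X$. We view $\mathcal O_{X_0}$ as a subsheaf of $\mathcal O_X$. A model of $X_{\le\lambda}$ is *equivariant* if the abstract group $GL_n(W)$ preserves this subsheaf.

### Previous results

Following Haboush [H], Kreidl [K] constructed projective subvarieties $D_\lambda$ of multigraded Hilbert schemes which map onto the Schubert varieties of $\mathrm{Gr}$. His maps are bijective over the open cell, but are not injective in general.

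Zhu [Z] proved that $X_c$ is the perfection of a proper algebraic space. Bhatt and Scholze [BS] constructed a determinant line bundle $\mathcal L$ on $X_c$ and proved, using Keel's semiampleness theorem, that it is ample. So $X_c$ is the perfection of a projective variety.

To my knowledge, the following three problems have remained open.

1. **Explicit sections.** Bhatt and Scholze write that they "are not able to give a direct construction of enough sections of $\mathcal L$ which would give a projective embedding" [BS, §1.2].

2. **Zhu's conjecture.** Zhu defined a canonical model of each Schubert variety and conjectured that it is normal and Cohen–Macaulay [Z, §B.2]. Normality is proved in [CX, Theorem 2.9]. For Schubert varieties in the admissible locus of a minuscule coweight, the conjecture holds by Anschütz–Gleason–Lourenço–Richarz [AGLR] and Cass–Lourenço [CL].

3. **A finite type structure.** Bhatt and Scholze ask whether $\mathrm{Gr}$ has a natural finite type structure [BS, §1.2]. Zhu observed that his canonical models do not assemble into one [Z, §B.2].

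### New results

Let $L=A\Lambda\in X_c(R)$, with $A\in M_n(W(R))$. Use digits to identify $\bar\Lambda=\Lambda/p^c\Lambda$ with $\mathbb A^{nc}$. Let $U$ and $V$ be matrices of indeterminates of sizes $nc\times c$ and $c\times nc$. View them as maps $\mathbb A^c\to\bar\Lambda$ and $\bar\Lambda\to\mathbb A^c$ that are linear in the digits. Define
$$\Phi_A:\bar\Lambda\times\mathbb A^c\to\bar\Lambda\times\mathbb A^c,\qquad (x,y)\mapsto(Ax+Uy,\ Vx),$$
where $Ax$ and the sum are computed in Witt vectors.

Put $d=(n+1)c$ and $q=p^{c-1}$, and let $\Phi_1,\dots,\Phi_d$ be the components of $\Phi_A$. The $j$-th Witt coordinate of a Witt vector is the $p^j$-th power of its $j$-th digit. Hence the $\Phi_i^q$ are ordinary forms of degree $q$ in $(x,y)$. Their coefficients are polynomials over $\mathbb F_p$ in $U$, $V$ and the digits of $A$. Set
$$F_A(U,V)=\operatorname{Res}(\Phi_1^q,\dots,\Phi_d^q)^{1/q^d}.$$
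Let $H$ be the finite-dimensional $k$-vector space spanned by the monomials in $U$ of degree $c$ with exponents in $q^{-d}\mathbb N$.

**Theorem A.**

1. *The coefficients of $F_A$ with respect to $V$ span a rank one direct summand $\mathrm{Pl}(L)$ of $R\otimes_k H$, which depends only on $L$.*
2. *The resulting morphism $\mathrm{Pl}:X_c\to\mathbb P(H)$ to the space of lines in $H$ is a closed immersion, and $\mathrm{Pl}^*\mathcal O(1)\cong\mathcal L$.*
3. *There is a section $\theta\in H^0(\mathrm{Gr},\mathcal L)$ which vanishes at a geometric point $L$ exactly when $L$ contains a nonzero vector all of whose digits in positions $j\ge0$ are zero. In particular $\theta(\Lambda)\ne0$.*

For $c=1$ we have $F_A=-V\operatorname{adj}(A)U \bmod p$, which gives the usual coordinates on the space of hyperplanes. In general $\mathrm{Pl}(L)$ is a perfect version of the classical Chow form [GKZ, Ch. 3] of the cone $L/p^c\Lambda$. Viewing lattices as cones is the idea of Haboush and Kreidl. Kreidl's maps fail to be injective because the Hilbert scheme remembers nonreduced structures on these cones, and the Chow form forgets exactly this information.

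The section $\theta$ is the analogue of the determinant section of Segal and Wilson [SW]. The proof of Theorem A also recovers projectivity of $X_c$ without Keel's theorem.

**Theorem B.** *Let $\lambda=(2,1,0,\dots,0)$. Assume that $n\ge6$, or that $n\ge4$ and $p\ge5$. Then no equivariant model of $X_{\le\lambda}$ is Cohen–Macaulay. In particular, Zhu's conjecture is false for every $p$.*

The last sentence follows because Zhu's model is equivariant. It is the unique weakly normal model whose function field is that of the open orbit, viewed as a homogeneous space under the unperfected Greenberg realization of $GL_n$ [Z, Proposition A.15 and §B.2]. This field is stable under $GL_n(W)$.

**Theorem C.** *Let $n\ge3$. Let $Z_1\hookrightarrow Z_2\hookrightarrow\cdots$ be closed immersions of $k$-schemes of finite type, with an isomorphism $\varinjlim Z_i^{\mathrm{perf}}\cong\mathrm{Gr}$. Then the action on $\mathrm{Gr}$ of some element of $SL_n(W[1/p])$ is not induced by an endomorphism of the ind-scheme $\varinjlim Z_i$.*

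So for $n\ge3$ the third problem has a negative answer, if a natural structure is required to be invariant under the $p$-adic group. I do not know whether Theorem C holds for $n=2$. Theorem B does not decide the conjecture of [CL] that the *perfect* Schubert varieties are $\varphi$-rational.

## 2. The determinant of a homogeneous map

A *homogeneous map* $f:\mathbb A^d_R\to\mathbb A^e_R$ is an $e$-tuple of elements of degree $1$ in $R[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$. Equivalently, it is a map $R'^d\to R'^e$, natural in the perfect $R$-algebra $R'$, that commutes with scalars.

Multiplication by $[t]$ multiplies every digit by $t$. So addition on $\bar\Lambda$ is homogeneous, and so is multiplication by a matrix over $W(R)$.

We use the following properties of the resultant of $d$ forms in $d$ variables [J, especially §5]. It is a polynomial with integer coefficients in the coefficients of the forms.

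- **(R1)** For linear forms it is the determinant. Over an algebraically closed field it vanishes exactly when the forms have a nontrivial common zero.
- **(R2)** It is multiplicative in each argument.
- **(R3)** If all $F_i$ have degree $a$ and all $G_i$ have degree $b$, then $\operatorname{Res}(F\circ G)=\operatorname{Res}(F)^{b^{d-1}}\operatorname{Res}(G)^{a^d}$.
- **(R4)** Suppose all $F_i$ have degree $a$, and $F_1,\dots,F_e$ involve only $x_1,\dots,x_e$. With a bar denoting the substitution $x_1=\dots=x_e=0$,
$$\operatorname{Res}(F)=\operatorname{Res}(F_1,\dots,F_e)^{a^{d-e}}\operatorname{Res}(\bar F_{e+1},\dots,\bar F_d)^{a^e}.$$

Given a homogeneous map $f:\mathbb A^d_R\to\mathbb A^d_R$, choose a power $q$ of $p$ such that all $f_i^q$ are ordinary forms, and define
$$\operatorname{Det}f=\operatorname{Res}(f_1^q,\dots,f_d^q)^{1/q^d}\in R.$$
By (R2) this does not depend on $q$. It commutes with base change. In this notation $F_A=\operatorname{Det}\Phi_A$.

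**Lemma 1.**

1. *$\operatorname{Det}$ agrees with $\det$ on linear maps. Over an algebraically closed field, $\operatorname{Det}f=0$ if and only if $f(x)=0$ for some $x\neq0$.*
2. *$\operatorname{Det}(f\circ g)=\operatorname{Det}f\cdot\operatorname{Det}g$.*
3. *If $f(x,y)=(f'(x),f''(x,y))$, with square diagonal blocks, then $\operatorname{Det}f=\operatorname{Det}f'\cdot\operatorname{Det}f''(0,\cdot)$.*

*Proof.* Parts 1 and 3 follow from (R1) and (R4).

For part 2, choose $q$ such that $F=(f_i^q)$ and $G=(g_i^q)$ consist of ordinary forms. Let $F^{(q)}$ be obtained by raising the coefficients of $F$ to the $q$-th power. The $q^2$-th powers of the components of $f\circ g$ are the components of $F^{(q)}\circ G$. By (R3) their resultant is $\operatorname{Res}(F)^{q^d}\operatorname{Res}(G)^{q^d}$. Now take $q^{2d}$-th roots. ∎

## 3. Proof of Theorem A

We use these known facts.

- **(F1)** Lattices are free Zariski-locally on $\operatorname{Spec}R$ [K, §2.1].
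- **(F2)** The $v$-topology on perfect schemes is subcanonical, and finite projective $W(R)$-modules satisfy $v$-descent [BS, Theorem 4.1]. Hence $X_c$ is a $v$-sheaf. Perfections of proper surjections are $v$-covers.
- **(F3)** Let $\widetilde X_c$ classify chains of lattices $\Lambda=L_0\supset\dots\supset L_c$ in which each $L_{i-1}/L_i$ is an invertible $R$-module. It is a tower of $\mathbb P^{n-1}$-bundles, hence the perfection of a projective variety. The map $\pi:\widetilde X_c\to X_c$, $L_\bullet\mapsto L_c$, is surjective on geometric points.
- **(F4)** One has $\pi_*\mathcal O=\mathcal O$, and $\mathcal L$ is the line bundle with $\pi^*\mathcal L=\bigotimes_iL_{i-1}/L_i$ [BS, §§7–8]. We use this only after proving that $\mathrm{Pl}$ is a closed immersion.

### 3.1. Factorization over a field

Let $K\supset k$ be algebraically closed and let $L=A\Lambda\in X_c(K)$. A *chart* for $L$ is an isomorphism $\psi:\Lambda/L\to\mathbb A^c$ of functors on perfect $K$-algebras with $\psi([t]z)=t\psi(z)$. Given a chart, put
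$$\alpha_\psi(U)=\operatorname{Det}\bigl(y\mapsto\psi(Uy)\bigr).$$
This is homogeneous of degree $c$ in $U$. Two charts differ by a homogeneous automorphism of $\mathbb A^c$. So by Lemma 1, $\alpha_\psi$ depends only on $L$, up to a factor in $K^\times$.

**Lemma 2.** *Charts exist, and $F_A(U,V)=\alpha_\psi(U)\beta(V)$ for some $\beta$, with both factors nonzero. The line $K\alpha_\psi$ determines $L$.*

*Proof.* Write $A=gDh$ with $g,h\in GL_n(W(K))$ and $D=\operatorname{diag}(p^{\lambda_i})$, where $\sum\lambda_i=c$. Let $\psi(z)$ consist of the digits in positions $j<\lambda_i$ of the $i$-th entry of $g^{-1}z$, for all $i$. This is a chart.

We have $\Phi_A=(g\times1)\circ\Phi'\circ(h\times1)$, where
$$\Phi'(x,y)=(z,w)=\bigl(Dx+g^{-1}(Uy),\ V(h^{-1}x)\bigr).$$
Split the coordinates as follows.

- Write $x=(x',x'')$, where $x'$ consists of the digits of each $x_i$ in positions $j<c-\lambda_i$.
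- Write $z=(z',z'')$, where $z'$ consists of the digits of each $z_i$ in positions $j<\lambda_i$.

Then $z'=\psi(Uy)$ depends only on $y$. The block $z''$ depends only on $(y,x')$, and equals $x'$ when $y=0$. So $(y,x',x'')\mapsto(z',z'',w)$ is block triangular. Lemma 1 gives $F_A=\alpha_\psi\beta$, with
$$\beta(V)=\pm\operatorname{Det}(g)\operatorname{Det}(h)\operatorname{Det}\bigl(x''\mapsto V(h^{-1}(0,x''))\bigr).$$
Here $g$ and $h$ are viewed as automorphisms of $\bar\Lambda$, so their determinants are nonzero.

The vectors $h^{-1}(0,x'')$ form a closed cone of dimension $c$ in $K^{nc}$. A general linear subspace of codimension $c$ meets this cone only at $0$. Hence $\beta\ne0$.

Likewise $\bar L=L/p^c\Lambda=g(D\bar\Lambda)$ is a closed cone of codimension $c$. For an injective matrix $U$ over $K$, Lemma 1 gives
$$\alpha_\psi(U)=0\iff \operatorname{im}U\cap\bar L\ne0.$$
Suppose $z\notin\bar L$. Then the image of $\bar L$ in the vector space $K^{nc}/Kz$ is a closed cone of dimension $nc-c$. So some $c$-dimensional linear subspace of $K^{nc}$ through $z$ meets $\bar L$ only at $0$.

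It follows that $\alpha_\psi\ne0$. It also follows that a nonzero $z$ lies in $\bar L$ if and only if $\alpha_\psi(U)=0$ for every injective $U$ with $z\in\operatorname{im}U$. This recovers $L$. ∎

### 3.2. The embedding

Let $L=A\Lambda\in X_c(R)$. The ring $R$ is reduced, so identities over $R$ can be checked at geometric points. By Lemma 2, $F_A$ has degree $c$ in $U$, so its coefficients with respect to $V$ lie in $R\otimes H$.

Form the matrix of coefficients of $F_A$, with rows indexed by monomials in $U$ and columns by monomials in $V$. By Lemma 2 it has rank exactly one at every point. Its image is therefore a rank one direct summand of $R\otimes H$, whose formation commutes with base change. At a geometric point this summand is $K\alpha_\psi$, so it depends only on $L$. This proves part 1. By (F1) we obtain a morphism $\mathrm{Pl}:X_c\to\mathbb P(H)$.

The morphism $\mathrm{Pl}$ is a monomorphism. Indeed, suppose $\mathrm{Pl}(A\Lambda)=\mathrm{Pl}(A'\Lambda)$. By Lemma 2 the two lattices agree at every geometric point. So all digits of $A^{-1}A'$ and $A'^{-1}A$ in negative positions vanish, and the lattices are equal.

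Let $Y\subset\mathbb P(H)$ be the image of $\mathrm{Pl}\circ\pi$. By (F3) it is closed, and we give it its perfect subscheme structure. Then $\mathrm{Pl}$ factors through $Y$. The $v$-cover $\widetilde X_c\to Y$ factors through $X_c$. So $X_c\to Y$ is both a monomorphism and an epimorphism of $v$-sheaves, hence an isomorphism. Thus $\mathrm{Pl}$ is a closed immersion.

### 3.3. The line bundle

Locally on $\widetilde X_c$, choose $b_i\in L_{i-1}$ whose class $\bar b_i$ generates $L_{i-1}/L_i$. The map
$$\mathbb A^c\to\Lambda/L_c,\qquad(t_i)\mapsto\textstyle\sum_i[t_i]b_i$$
is an isomorphism of functors. Let $\psi_b$ be its inverse, and put $\alpha_b=\operatorname{Det}(\psi_b\circ U)$. At every geometric point $\psi_b$ is a chart. So $\alpha_b$ generates $\pi^*\mathrm{Pl}^*\mathcal O(-1)$.

Let $b'$ be another choice, with $\bar b_i'=r_i\bar b_i$. The $i$-th component of $\psi_b\psi_{b'}^{-1}$ depends only on $t_1,\dots,t_i$, and equals $r_it_i$ when $t_1=\dots=t_{i-1}=0$. By Lemma 1, $\alpha_b=r_1\cdots r_c\,\alpha_{b'}$. Hence
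$$\alpha=\alpha_b\otimes\bar b_1\otimes\dots\otimes\bar b_c$$
is independent of $b$. By (F4) it is an element of $H\otimes H^0(X_c,\mathcal L)$ which trivializes $\mathrm{Pl}^*\mathcal O(-1)\otimes\mathcal L$. This proves part 2. The coefficients of $\alpha$ are the sections of $\mathcal L$ that define the embedding.

### 3.4. The section $\theta$

On $\mathrm{Gr}_m\cong X_{nm}$ we use chains starting at $p^{-m}\Lambda$. Let $\theta_m$ be the value of $\alpha$ at the digit-linear map
$$U_m(y_1,\dots,y_m)=\sum_{j=1}^m[y_j]p^{-j},\qquad y_j\in\mathbb A^n.$$
By Lemma 1, $\theta_m$ has the zero locus described in part 3.

The determinant bundle of $\mathrm{Gr}_{m+1}$ restricts to that of $\mathrm{Gr}_m$. The identification comes from prefixing a chain with the standard chain from $p^{-m-1}\Lambda$ to $p^{-m}\Lambda$, with its standard generators. If $\tilde b$ is the extended list of generators, then $\psi_{\tilde b}\circ U_{m+1}$ is block triangular. Its diagonal blocks are the identity and $\psi_b\circ U_m$. Hence $\theta_{m+1}$ restricts to $\theta_m$, and these sections define $\theta$. ∎

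## 4. Proof of Theorem B

Write $n=3+r$ and $X=X_{\le\lambda}$. The $k$-points of $X$ are the lattices with $\Lambda/L\cong W/p^2\oplus k$ or $\Lambda/L\cong k^3$. The variety $X$ is irreducible of dimension $3n-5$. The lattices of the second kind form a perfected Grassmannian $\Sigma$ of dimension $3(n-3)$, so $\Sigma$ has codimension $4$.

Let $X_0$ be an equivariant model of $X$. We will find a vector bundle, together with some of its tensor or symmetric powers, among the graded pieces of $\mathcal O_{X_0}$. We then show that their intermediate cohomology cannot all vanish.

### 4.1. A graded open subset

Let $\Lambda'\subset\Lambda$ be spanned by $e_1,e_2,e_3$. Let $C$ be the Schubert variety of lattices $L'\subset\Lambda'$ for the partition $(2,1,0)$. It consists of the point $o=p\Lambda'$ and an open set $C^\circ$, on whose $k$-points $GL_3(W)$ acts transitively.

Let $Q\to C$ classify pairs $(L',z)$ with $z\in\Lambda'/L'$. Where $L'=A\Lambda'$, the map $z\mapsto p^3A^{-1}z$ identifies $Q$ with the kernel of $A$ on $\Lambda'/p^3\Lambda'$. This is a closed cone in relative affine space. So the fibre power $Q^m$ is affine over $C$. Its functions are graded by $\mathbb N[1/p]^m$, with degree zero part $\mathcal O_C$. Setting $z_i=0$ retains exactly the components whose $i$-th degree is zero.

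Let $Y\subset X$ be the open set where $L\to\Lambda/\Lambda'$ is surjective. A point of $Y$ is determined by $L'=L\cap\Lambda'$ and by the classes $z_i\in\Lambda'/L'$ with $e_{3+i}-z_i\in L$. Since $\Lambda/L=\Lambda'/L'$, this gives $Y\cong Q^r$. Let $\rho:Y\to C$ be the projection. Then $\rho^{-1}(o)=Y\cap\Sigma$.

The following automorphisms of $Y$ come from $GL_n(W)$, so they preserve $\mathcal O_{X_0}$:

- the natural action of $GL_3(W)$;
- permutations of the $z_i$;
- the scalings $z_i\mapsto[t]z_i$, for $t\in k^\times$;
- the translations $z_i\mapsto z_i+w$, for $w\in W^3$.

Put $\mathcal B=\rho_*(\mathcal O_{X_0}|_Y)$. Distinct multidegrees give distinct characters of $(k^\times)^r$. So $\mathcal B=\bigoplus_{\mathbf d}\mathcal B_{\mathbf d}$ is graded.

For an affine open $S\subset C$, the open set $\rho^{-1}(S)$ is affine in $X$, hence also in $X_0$. So $\mathcal B(S)$ is a finitely generated $k$-algebra. It follows that $\mathcal O:=\mathcal B_0$ defines a model of $C$, that each $\mathcal B_{\mathbf d}$ is a coherent $\mathcal O$-module, and that the degrees occurring have bounded denominators.

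### 4.2. The lowest graded piece

Let $\mathcal A_b=\mathcal B_{(b,0,\dots,0)}$, and view $\mathcal A=\bigoplus_b\mathcal A_b$ as a sheaf of functions on $Q$. Some $p^e$-th power of each function on $Q$ lies in $\mathcal A$. So there is a least $a>0$ with $\mathcal A_a\ne0$.

Consider a function on $Q^m$, defined over an open subset of $C$. Call it *admissible* if every substitution of elements of $W^3$ for all but one of the variables gives a section of $\mathcal A$. We record three observations.

- Sections of $\mathcal B$ are admissible. To see this, translate, set variables to zero, and permute. Similarly $f(\sum_{i\in I}z_i)$ is admissible for $f\in\mathcal A$ and $I\subset\{1,\dots,m\}$.
- Admissible functions form a $k$-vector space stable under scalings. So their homogeneous components are admissible.
- If a nonzero admissible function has multidegree $(d_i)$, then each $d_i$ is $0$ or at least $a$. Indeed, $W^3$ surjects onto each closed fibre of $Q$, so some substitution for the other variables gives a nonzero function.

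Let $f\in\mathcal A_a$. By these observations, $f(z+z')$ has components only in bidegrees $(a,0)$ and $(0,a)$. Hence $f$ is additive.

An additive function with values in characteristic $p$ kills $pQ$. This is where mixed characteristic enters. So every additive function $f$ of degree $b$ satisfies
$$f\Bigl(\sum_{i=1}^3[t_i]e_i+pw\Bigr)=\sum_{i=1}^3t_i^{\,b}f(e_i).\tag{1}$$
If $f\ne0$, then $t\mapsto t^b$ must be additive, so $b\in p^{\mathbb Z}$. In particular $a\in p^{\mathbb Z}$.

By (1), the map $f\mapsto(f(e_1),f(e_2),f(e_3))$ embeds $\mathcal A_a$ in $\mathcal V:=\mathcal O^3$. The embedding is $GL_3(W)$-equivariant when $\mathcal V$ is viewed as the sheaf of forms $\sum f_it_i^a$. Its cokernel is generically locally free, hence locally free on $C^\circ$ by transitivity. So
$$\mathcal E:=\mathcal A_a|_{C^\circ}$$
is a nonzero subbundle of $\mathcal V|_{C^\circ}$. At the point $L'=\langle p^2e_1,pe_2,e_3\rangle$, the function $f(e_3)$ vanishes for every local section $f$. Hence $\mathcal E$ has rank $1$ or $2$.

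Let $\Gamma^j\mathcal E\subset\mathcal E^{\otimes j}$ be the bundle of symmetric tensors.

**Lemma 3.** *Over $C^\circ$, the following bundles occur among the $\mathcal B_{\mathbf d}$:*

1. *$\mathcal E^{\otimes j}$, for $1\le j\le r$;*
2. *$\Gamma^j\mathcal E$, for $1\le j<p$.*

*Proof.* An admissible function $h$ on $Q^j$ of multidegree $(a,\dots,a)$ is additive in each variable. By (1) it is determined by the tensor $(h(e_{i_1},\dots,e_{i_j}))\in\mathcal V^{\otimes j}$. By admissibility this tensor lies in each of the $j$ subbundles $\mathcal V\otimes\dots\otimes\mathcal E\otimes\dots\otimes\mathcal V$. Their intersection is $\mathcal E^{\otimes j}$.

Conversely, if $j\le r$, then $f_1(z_1)\cdots f_j(z_j)$ lies in $\mathcal B$ for all sections $f_i$ of $\mathcal E$. So $\mathcal B_{(a,\dots,a,0,\dots,0)}\cong\mathcal E^{\otimes j}$. This proves part 1.

For part 2, let $f\in\mathcal A_{ja}$ and put
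$$\Delta^mf(z_1,\dots,z_m)=\sum_{I\subset\{1,\dots,m\}}(-1)^{m-|I|}f\Bigl(\sum_{i\in I}z_i\Bigr).$$
This function is symmetric and admissible, and vanishes when some $z_i$ is zero. So each of its components has $d_i\ge a$ for all $i$, and $\sum d_i=ja$. Hence $\Delta^mf=0$ for $m>j$, and we obtain an $\mathcal O$-linear map
$$\Delta^j:\mathcal A_{ja}|_{C^\circ}\to\Gamma^j\mathcal E.$$
It sends $f_1\cdots f_j$ to $\sum_\sigma f_{\sigma(1)}\otimes\dots\otimes f_{\sigma(j)}$. Since $j!$ is invertible, it is surjective.

To prove injectivity, let $f\ne0$ and take $m$ maximal with $\Delta^mf\ne0$. Since $\Delta^{m+1}f=0$, the function $\Delta^mf$ is additive in each variable, and so are its components. So each degree $d_i$ of a nonzero component is a power of $p$, with $a\le d_i\le ja<pa$. Thus all $d_i=a$, and $m=j$. ∎

### 4.3. The contradiction

Assume that $X_0$ is Cohen–Macaulay. Let $S\subset C$ be an affine neighbourhood of $o$, and let $S^\circ=S\setminus\{o\}$. Put $O=\mathcal O(S)$, and let $\mathfrak m\subset O$ be the ideal of $o$.

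The closed set $\rho^{-1}(o)$ has codimension $4$ in the affine Cohen–Macaulay variety $\rho^{-1}(S)\subset X_0$. So the local cohomology of $\mathcal O_{X_0}$ along it vanishes in degrees below $4$. Taking graded pieces gives
$$H^0(S^\circ,\mathcal O)=O,\qquad H^1(S^\circ,\mathcal B_{\mathbf d})=H^2(S^\circ,\mathcal B_{\mathbf d})=0\quad\text{for all }\mathbf d.\tag{2}$$

We claim that
$$H^0(S^\circ,\mathcal E)\subset\mathfrak m\,O^3.\tag{3}$$
Let $f\in H^0(S^\circ,\mathcal E)$. By (2), each $f(e_i)$ lies in $O$. Write $\{i,j,l\}=\{1,2,3\}$ and consider the curve
$$L'_t=\langle pe_i,\ pe_j+[t]e_i,\ pe_l\rangle,\qquad t\in\mathbb A^1.$$
It lies in $C$, and $L'_0=o$. For $t\neq0$, the class of $e_i$ in $\Lambda'/L'_t$ is divisible by $p$. So $f(e_i)$ vanishes at all points $L'_t\in S^\circ$, and therefore at $o$. This proves (3).

Recall that by hypothesis $r\ge3$ or $p\ge5$.

**Case 1: $\mathcal E$ has rank $1$.** Here $\Gamma^j\mathcal E=\mathcal E^{\otimes j}$. So under either hypothesis, Lemma 3 and (2) give
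$$H^1(S^\circ,\mathcal E^{\otimes2})=H^2(S^\circ,\mathcal E^{\otimes3})=0.$$
The three coordinates of $\mathcal E\subset\mathcal V$ define an exact Koszul complex on $S^\circ$:
$$0\to\mathcal E^{\otimes3}\to(\mathcal E^{\otimes2})^{\oplus3}\to\mathcal E^{\oplus3}\to\mathcal O\to0.$$
Hence $H^0(S^\circ,\mathcal E)^{\oplus3}\to O$ is surjective. By (3) its image lies in $\mathfrak m$, a contradiction.

**Case 2: $\mathcal E$ has rank $2$.** The wedge product gives exact sequences on $S^\circ$:
$$0\to\Gamma^2\mathcal E\to\mathcal E\otimes\mathcal V\to\wedge^2\mathcal V\to0,$$
$$0\to\mathcal E^{\otimes2}\to\mathcal E\otimes\mathcal V\to\wedge^2\mathcal V/\wedge^2\mathcal E\to0.$$
By Lemma 3 and (2), at least one of them remains exact on global sections. In either case (3) gives
$$\wedge^2O^3=\mathfrak m\cdot\wedge^2O^3+H^0(S^\circ,\wedge^2\mathcal E).$$
By Nakayama's lemma, the submodule $H^0(S^\circ,\wedge^2\mathcal E)$ equals $\wedge^2O^3$ after localization at $\mathfrak m$. But the first module has rank at most $1$ and the second has rank $3$. This contradiction proves Theorem B. ∎

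## 5. Proof of Theorem C

Suppose that every element of $SL_n(W[1/p])$ is induced by an endomorphism of $Z=\varinjlim Z_i$. Let $x_0$ be the standard lattice, and put $\mathcal R=\varprojlim\mathcal O_{Z_i,x_0}$. The transition maps in this limit are surjective.

Let $P_s$ be the local ring at $0$ of the perfect affine space $\mathbb A^s$. A morphism $\phi:\mathbb A^s\to\mathrm{Gr}$ factors through some $Z_i^{\mathrm{perf}}$. So if $\phi(0)=x_0$, each $f\in\mathcal R$ has a pullback $f\circ\phi\in P_s$.

Let $u_{ij}(w)$ be the elementary matrix with entry $w$ in position $(i,j)$, and put
$$g_m(t)=u_{13}([t]p^{-m}).$$

**Step 1: the model of a line.** The map $t\mapsto g_1(t)x_0$ is an immersion of $\mathbb A^1$. Its image is an affine chart of the projective line of lattices strictly between
$$\langle e_1,e_2,pe_3,e_4,\dots\rangle\quad\text{and}\quad\langle p^{-1}e_1,e_2,e_3,\dots\rangle.$$
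The corresponding reduced subscheme of $Z$ is a curve. The elements $g_1(\tau)$, $\tau\in k$, act transitively on its $k$-points, so it is smooth. Its function field is a finitely generated subfield of $k(t^{1/p^\infty})$ with perfection $k(t^{1/p^\infty})$. It therefore equals $k(t^\epsilon)$ for some $\epsilon\in p^{\mathbb Z}$. Consequently
$$\{f(g_1(t)x_0):f\in\mathcal R\}=k[t^\epsilon]_{(t^\epsilon)}.\tag{4}$$

A *path* is an element $h(t)\in SL_n\bigl(W(k[t^{1/p^\infty}])[1/p]\bigr)$ with $h(0)=1$. Call it *good* if
$$f(h(t)x_0)-f(x_0)\in t^\epsilon P_1\qquad\text{for all }f\in\mathcal R.$$
By (4), $g_1$ is good. The group $SL_n(W)$ fixes $x_0$, so its elements conjugate good paths to good paths. Since $n\ge3$, all the paths $u_{ij}(\pm[t]p^{-1})$ are conjugate to $g_1$ in this way, so they are good.

**Step 2: products of good paths.** We claim that for good paths $h_1,\dots,h_s$ and $f\in\mathcal R$,
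$$f\bigl(h_1(t_1)\cdots h_s(t_s)x_0\bigr)-f(x_0)\in(t_1^\epsilon,\dots,t_s^\epsilon)P_s.\tag{5}$$

Choose $i$ such that the product map factors through $Z_i^{\mathrm{perf}}$. Represent $f$ by a function $f_i$ on an open neighbourhood of $x_0$ in $Z_i$. Its pullback $\Psi(t',t_s)$, where $t'=(t_1,\dots,t_{s-1})$, is defined on a neighbourhood $N$ of $0$.

Let $\tau\in k^{s-1}$ with $(\tau,0)\in N$, and put $\gamma=h_1(\tau_1)\cdots h_{s-1}(\tau_{s-1})$. Lift the germ of $f_i$ at $\gamma x_0$ to $\varprojlim_j\mathcal O_{Z_j,\gamma x_0}$, and pull it back by $\gamma$. This gives $f'\in\mathcal R$ with $\Psi(\tau,t)=f'(h_s(t)x_0)$. Since $h_s$ is good, $\Psi(\tau,t)-\Psi(\tau,0)$ is divisible by $t^\epsilon$.

Write $\Psi(t',t_s)-\Psi(t',0)$ as a quotient of elements of $k[t_1^{1/p^\infty},\dots,t_s^{1/p^\infty}]$, with denominator nonzero at $0$. For $b<\epsilon$, the coefficient of $t_s^b$ in the numerator vanishes at a dense set of points $\tau$, so it is zero. Thus $\Psi(t',t_s)\equiv\Psi(t',0)$ modulo $t_s^\epsilon$. Induction on $s$ proves (5).

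**Step 3: $g_2$ is good.** The commutator of $u_{12}([x]p^{-1})$ and $u_{23}([y]p^{-1})$ is $g_2(xy)$. So (5) gives
$$f(g_2(xy)x_0)-f(x_0)\in(x^\epsilon,y^\epsilon)P_2.$$
If $f(g_2(t)x_0)-f(x_0)$ is nonzero, it is a unit times $t^b$ for some $b$. Then $(xy)^b\in(x^\epsilon,y^\epsilon)P_2$, which forces $b\ge\epsilon$. So $g_2$ is good, and so is its conjugate $g_2^{-1}$.

**Step 4: the carry.** Witt vector addition gives $[x]+[y]-[x+y]\equiv p[\kappa]\pmod{p^2}$, where
$$\kappa=-\sum_{0<i<p}\frac1p\binom pi\,x^{i/p}y^{1-i/p}.$$
Hence
$$g_2(x)\,g_2(y)\,g_2(x+y)^{-1}x_0=g_1(\kappa)x_0.$$
By (4) we may choose $f$ with $f(g_1(t)x_0)=t^\epsilon$. Since $\epsilon$ is a power of $p$, (5) gives
$$\kappa^\epsilon\in\bigl(x^\epsilon,y^\epsilon,(x+y)^\epsilon\bigr)P_2=(x^\epsilon,y^\epsilon)P_2.$$
Frobenius is an automorphism of $P_2$, so $\kappa\in(x,y)P_2$. But the monomials $x^by^{b'}$ with $0\le b,b'<1$ form a basis of $P_2/(x,y)P_2$, and $\kappa$ is a nonzero linear combination of them. This contradiction proves Theorem C. ∎
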